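\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\sse}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Morse-Novikov theory of real analytic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed manifold carrying a real analytic foliation of codimension one has vanishing $L^2$-Betti numbers in every degree, whatever its fundamental group. Furthermore we determine which closed manifolds of dimension at least six with fundamental group $\Z$ carry such a foliation: their Alexander polynomials are non-zero, and each irreducible factor has its first or its last coefficient equal to $\pm1$. Both proofs cut along leaves and treat the two sides separately, as Chantraine and Murphy do to count Lagrangian intersections in conformal symplectic geometry.
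\end{abstract}

\maketitle

\section{Introduction}

A codimension one foliation is \emph{real analytic} if it can be defined by real analytic charts. The question of which closed manifolds carry one goes back to Haefliger \cite{Hae}. He proved that such a foliation has no \emph{null-transversal}, that is, no null-homotopic closed curve transverse to the leaves, and he deduced that the fundamental group is infinite. Further restrictions follow from work of Novikov \cite{Nov} and Goodman \cite{Goo}, mainly in dimension three, and of Plante \cite{Pla} under growth assumptions on the group; see also the survey \cite{Law}. For smooth foliations the question was answered by Thurston \cite{Thu}: the Euler characteristic is the only obstruction. As far as we know, the analytic question has remained open even for manifolds with fundamental group $\Z$.

For an example, let $\beta$ be a closed $1$-form on a closed manifold $M$, with primitive $b$ on the universal cover $\wt M$. Let $F$ be a function without \emph{$\beta$-critical points}, meaning that $dF-F\beta$ has no zero. Then the level sets of $Fe^{-b}$ descend to a foliation of $M$, and we can make it analytic by approximation. The same works for a map $F:M\to\R P^1$, which we say has no $\beta$-critical point if $Fe^{-b}:\wt M\to\R P^1$ is a submersion.

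Chantraine and Murphy \cite{CM} bound the number of $\beta$-critical points of a generic function from below by the Novikov-Betti numbers of $\beta$. They cut along $\{F=0\}$, apply Morse-Novikov theory to the closed form $d\log|F|-\beta$ on each side, and recombine the sides by Mayer-Vietoris. Their aim is to count Lagrangian intersections, but the bound is also an obstruction to the existence of the foliations above.

A general analytic foliation has no form $\beta$ and no preferred leaf. What remains is that \emph{every} leaf cuts $\wt M$ into a positive and a negative side. We run a Novikov type argument on the positive side of each leaf, and we show that the error made in recombining them has a sign. This gives our first theorem. Manifolds are connected throughout, and foliations have codimension one.

\begin{thm}\label{thm:L2}
Let $M$ be a closed manifold with a real analytic foliation, or more generally with a $C^1$ foliation without null-transversal. Then all $L^2$-Betti numbers of $M$ vanish.
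\end{thm}

\begin{coro}\label{cor:L2}
For such a manifold, $\pi_1M$ has at most two ends and has deficiency at most one. If $M$ is oriented its signature is zero.
\end{coro}

Since $\chi(M)$ is the alternating sum of the $L^2$-Betti numbers, Theorem \ref{thm:L2} says that in the analytic case Thurston's condition holds degree by degree. For instance, let $N$ have dimension $n\geq6$ and $\chi(N)=0$. Then $N\#(S^2\times S^{n-2})\#(S^3\times S^{n-3})$ has the fundamental group of $N$ and has smooth foliations, but it has no analytic one.

Our second theorem is a complete answer in the first case left open by Haefliger's result. When $\pi_1M=\Z$, we write $\Delta_i\in\Z[t^{\pm1}]$ for the \emph{Alexander polynomial} of $M$ in degree $i$, the order of the module $H_i(\wt M;\Z)$. Prime numbers count as irreducible polynomials.

\begin{thm}\label{thm:Z}
Let $M$ be a closed manifold of dimension $n\geq6$ with $\pi_1M=\Z$. The following are equivalent.
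\begin{enumerate}
\item $M$ has a real analytic foliation.
\item $M$ has a $C^1$ foliation without null-transversal.
\item Every $\Delta_i$ is non-zero, and each of its irreducible factors has its highest or its lowest coefficient equal to $\pm1$.
\item There are a closed $1$-form $\beta$ and a smooth map $F:M\to\R P^1$ without $\beta$-critical point.
\end{enumerate}
\end{thm}

In Example \ref{ex:knots} we give two manifolds with the fundamental group and the homology of $S^1\times S^{n-1}$, and with vanishing $L^2$-Betti numbers. Neither fibers over the circle, and exactly one has an analytic foliation. A torsion-free group with two ends is $\Z$, so the two theorems settle the existence question in dimension at least six for all torsion-free groups with more than one end. For one-ended groups we obtain only the necessary condition of Theorem \ref{thm:L2}.

For fibrations over the circle Theorem \ref{thm:L2} is L\"uck's theorem on mapping tori \cite{Lu1}, which Farber extended to Morse inequalities for closed $1$-forms \cite{Fa1}. When the leaf space of $\wt M$ is a line, the analytic step of our proof is a form of Linnell's theorem on ordered groups \cite{Lin} and of Jensen's inequality for subdiagonal algebras \cite{Arv,Lab}. The new point is to allow the leaf space to branch. Theorem \ref{thm:Z} should be compared with the fibering theorem of Browder and Levine \cite{BL}, which requires \emph{both} extreme coefficients to be $\pm1$. Its proof uses handle arguments in the manner of Farber \cite{Fa2} and Latour \cite{Lat}. Homological restrictions on foliations whose holonomy comes from an action on the line were studied by Meigniez \cite{Mei}.

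The paper is organized as follows. Section \ref{sec:def} describes the space of leaves and proves a counting formula for its branching. Section \ref{sec:overview} recalls what we need about $L^2$-homology, Novikov rings and handles. Theorem \ref{thm:L2} is proved in Section \ref{sec:L2}, and Theorem \ref{thm:Z} in Section \ref{sec:Z}.

\section{Main definitions}\label{sec:def}

In this section $M$ is closed, $\pi=\pi_1M$, and $M$ carries a cooriented $C^1$ foliation without null-transversal.

\subsection{The space of leaves}
Let $\LL$ be the set of leaves of the lifted foliation of $\wt M$. We write $\lambda<\mu$ if some positively transverse path goes from $\lambda$ to $\mu$. We use the following classical facts, see \cite{CC}.
\begin{itemize}
\item[(L1)] The relation $<$ is a $\pi$-invariant strict partial order. Indeed a concatenation of positive and leafwise paths, at least one of them positive, can be deformed to a positive path, and $\wt M$ has no closed transversal.
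\item[(L2)] Each leaf $\lambda$ is a properly embedded hypersurface of the simply connected manifold $\wt M$, so its complement has two components. We denote the corresponding sets of leaves by $\lambda^-$ and $\lambda^+$. Positive paths cross $\lambda$ only from $\lambda^-$ to $\lambda^+$.
\item[(L3)] Two positive paths starting on the same leaf meet the same leaves near their starting points, by holonomy. The same holds for paths ending on the same leaf.
\end{itemize}
For $\lambda\leq\mu$, the \emph{segment} $[\lambda,\mu]$ is $\{\nu:\lambda\leq\nu\leq\mu\}$. By (L2) it is the set of leaves met by any positive path from $\lambda$ to $\mu$. Hence it is ordered like a compact interval, possibly a point.

\begin{ex}
For the foliation defined by a nowhere vanishing closed $1$-form, $\LL$ is a line. In general $\LL$ is a non-Hausdorff $1$-manifold, and $\lambda^+$ contains leaves which are not comparable to $\lambda$.
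\end{ex}

\subsection{Junctions}

\begin{definition}
Two leaves $\lambda,\mu$ \emph{merge} if $(\lambda,\nu]=(\mu,\nu]$ for some $\nu$ greater than both. By (L3) this is an equivalence relation. A \emph{junction} is an equivalence class with at least two elements.
\end{definition}

If $\lambda\neq\mu$ merge, then $[\mu,\nu]$ misses $\lambda$ and meets $\lambda^+$. Therefore $\mu\in\lambda^+$, and likewise $\lambda\in\mu^+$. It follows that two leaves of one segment never merge. It also follows that the connected set $\lambda^-\cup\{\lambda\}$ lies in $\mu^+$. So the sets $\lambda^-\cup\{\lambda\}$, for $\lambda$ in a given junction, are pairwise disjoint.

A \emph{tree} is a finite union $T\sse\LL$ of segments, each of which meets the union of the previous ones. A \emph{root} of $T$ is a leaf $\lambda\in T$ with $T\cap\lambda^-=\varnothing$. Trees have two obvious properties.
\begin{itemize}
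\item[(T1)] If $\nu\notin T$, then $T\sse\nu^+$ or $T\sse\nu^-$.
\item[(T2)] If $\nu\in T$ is not a root, then $T$ contains $[\mu,\nu]$ for some $\mu<\nu$.
\end{itemize}
For (T2), note that otherwise the segments meeting $\nu^-$ would lie in $\nu^-$, and would be disjoint from the other segments. We write $a_+=\max(a,0)$.

\begin{prop}\label{prop:euler}
For every tree $T$,
$$\#\{\text{roots of }T\}-\sum_{v\text{ junction}}\big(\#(v\cap T)-1\big)_+=1.$$
\end{prop}

\begin{proof}
This holds for a segment. We add to $T$ a segment $J=[a,a']$ which meets it. By (T1), $T\cap J$ is a subinterval of $J$. Let $c$ be its infimum in $J$.

If $\nu\in J\sm T$ and $\nu>c$, then $T\sse\nu^-$, so $\nu$ merges with no leaf of $T$. Suppose that $\nu\in J$ with $\nu<c$ merges with $\mu\in T$. Then $\mu<\nu'$ for some $\nu'\in(\nu,c)$, so $T$ meets both sides of $\nu'$, contradicting (T1). Thus only $c$ can change the sum over junctions. Moreover only $a$ can be a new root. Finally, if $J$ meets $\lambda^-$ for a root $\lambda$ of $T$, then $\lambda\in J$, and so $\lambda=c>a$.

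If $c\in T$ and $c=a$, nothing changes. If $c\in T$ and $c>a$, then $c$ is a root of $T$ by (T2) and (L3), and it is replaced by the root $a$. If $c\notin T$, then $a$ is a new root and no root is lost. In that case one of the segments $J'$ of $T$ contains an interval $(c,\nu]$ of $J$. The infimum of this interval in $J'$ is a leaf of $T$ which merges with $c$, so the sum over junctions also increases by one.
\end{proof}

\subsection{Increasing operators}

\begin{definition}
Let $X$ be a free $\pi$-set with finitely many orbits, with an equivariant map $\ell:X\to\LL$. An \emph{increasing operator} is a $\pi$-invariant real matrix $(A_{yx})_{y,x\in X}$, with finitely many non-zero entries in each column, such that $A_{yx}\neq0$ implies $\ell(x)<\ell(y)$.
\end{definition}

For the foliation of a closed $1$-form, $1-A$ is then invertible over the Novikov ring. The next proposition is the usual reason why Novikov homology vanishes in that case. We send each simplex to the leaf through its barycenter.

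\begin{prop}\label{prop:push}
For a fine enough triangulation of $M$, the identity of $C_*(\wt M;\Z)$ is chain homotopic over $\Z[\pi]$ to a chain map $A$ which is increasing in each degree.
\end{prop}

\begin{proof}
Fix a metric on $M$, and let $\phi$ be the time one map of a positively transverse vector field. By compactness there is $\delta>0$ such that, in $\wt M$, every point within $\delta$ of $\phi(x)$ is the end of a positive path from $x$. Triangulate so that $\sigma$ and $\phi(\sigma)$ have diameter less than $\delta/2$ for each simplex $\sigma$. A simplicial approximation of $\phi$, defined on a subdivision, is a cellular map homotopic to the identity. Lift this homotopy, and let $A$ be the chain map at its end. The simplices occurring in $A\sigma$ meet $\phi(\sigma)$, so $A$ is increasing.
\end{proof}

Let $A$ be any increasing operator. Put $N(x)=\{x\}\cup\{y:A_{yx}\neq0\}$, and call $x,x'$ \emph{adjacent} if $N(x)\cap N(x')\neq\varnothing$. This makes $X$ a locally finite graph with a loop at each vertex. Define
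$$X_\lambda=\ell^{-1}(\lambda),\qquad X_\lambda^\pm=\ell^{-1}(\lambda^\pm\cup\{\lambda\}).$$
For a finite set $Z\sse X$ and a junction $v$, let
\begin{align*}
r(Z)&=\#\{\lambda\in\LL: Z\sse X_\lambda^+,\ Z\cap X_\lambda\neq\varnothing\},\\
n_v(Z)&=\#\{\lambda\in v: Z\cap X_\lambda^-\neq\varnothing\}.
\end{align*}

\begin{coro}\label{cor:count}
If $Z$ is finite, non-empty and connected, then
$$r(Z)-\sum_v\big(n_v(Z)-1\big)_+=1.$$
In particular at most $\#Z-1$ junctions satisfy $n_v(Z)\geq2$.
\end{coro}

\begin{proof}
The union $T$ of the segments $[\ell(x),\ell(y)]$, for $x\in Z$ and $y\in N(x)$, is a tree. Each of its leaves is greater than or equal to a leaf of $\ell(Z)$. By (L2) it therefore has $r(Z)$ roots, and every leaf of $v\cap T$ is counted by $n_v(Z)$. If $n_v(Z)\geq2$, then for each counted leaf $\lambda$ the tree meets both $\lambda^-\cup\{\lambda\}$ and $\lambda^+$, so $\lambda\in T$. Hence $(\#(v\cap T)-1)_+=(n_v(Z)-1)_+$ in all cases, and Proposition \ref{prop:euler} applies.
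\end{proof}

\section{Overview of $L^2$-homology and Morse-Novikov theory}\label{sec:overview}

We refer to \cite{Lu2} for $L^2$-invariants, to \cite{Fa2} for Novikov rings, and to \cite{Ker,Mil} for handles.

\subsection{Traces}
Let $\pi$ act freely on a set $Y$, possibly with infinitely many orbits. For a bounded equivariant operator $K$ on $\ell^2(Y)$ we set
$$\Tr K=\sum_{y\in Y/\pi}K_{yy},\qquad \|K\|_2^2=\sum_{y\in Y/\pi}\|Ke_y\|^2,$$
whenever these sums converge. Clearly $\|RK\|_2\leq\|R\|\,\|K\|_2$. A sum over $(Y\times Y)/\pi$ can be organized by either coordinate. This gives $\|K^*\|_2=\|K\|_2$ and, for operators of finite $2$-norm,
$$\Tr(K_1K_2)=\Tr(K_2K_1),\qquad |\Tr(K_1K_2)|\leq\|K_1\|_2\|K_2\|_2.$$

When $Y/\pi$ is finite, the \emph{dimension} of a closed invariant subspace is the trace of the projection onto it. An injective equivariant operator between two such subspaces cannot lower the dimension. The \emph{$L^2$-Betti numbers} of $M$ are $b_i^{(2)}=\dim\ker\dd_i-\dim\overline{\operatorname{im}\dd_{i+1}}$, computed on the $\ell^2$ chains of $\wt M$. They are multiplied by $d$ in a $d$-fold cover.

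\subsection{The two Novikov rings}
Let $\Lambda=\Z[t^{\pm1}]$. Let $S_+$ (resp.\ $S_-$) be the set of elements whose highest (resp.\ lowest) coefficient is $\pm1$, and put $S=S_+S_-$. These three sets are multiplicative and contain all divisors of their elements. The rings $S_\pm^{-1}\Lambda$ are the rational parts of the Novikov rings of the two generators of $H^1(\Z;\Z)$.

Condition (3) of Theorem \ref{thm:Z} says that every $\Delta_i$ lies in $S$. It is equivalent to
\begin{equation}\label{eq:acyclic}
S^{-1}H_*(\wt M;\Z)=0.
\end{equation}
Indeed a finitely generated torsion module has a finite filtration with quotients $\Lambda/\mathfrak p$, for non-zero primes $\mathfrak p$. The principal primes which occur are generated by the irreducible factors of its order. The others have finite index, so they contain some $t^m-1\in S$.

Call a square matrix over $\Lambda$ \emph{special} if it is triangular for some ordering of the indices, with diagonal entries in $S_+\cup S_-$.

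\begin{prop}\label{prop:factor}
Let $D$ be a square matrix over $\Lambda$ which is invertible over $S^{-1}\Lambda$. Then $DR=s\cdot\mathrm{Id}$ for some $s\in S$ and some product $R$ of special matrices.
\end{prop}

\begin{proof}
By Fatou's lemma on rational power series, $S_-^{-1}\Lambda=\Q(t)\cap\Z((t))$. This ring is Euclidean for the absolute value of the lowest coefficient. Indeed, long division by increasing powers either reaches a smaller remainder after finitely many steps, or shows that the quotient lies in $\Z((t))$. Hence $D=E_1D_0E_2$, where $D_0$ is diagonal and $E_1,E_2$ are products of elementary matrices over $S_-^{-1}\Lambda$. The diagonal entries of $D_0$ are units of $S^{-1}\Lambda$, so they are quotients of elements of $S$. Now clear denominators in each factor of $D^{-1}=E_2^{-1}D_0^{-1}E_1^{-1}$, and note that a diagonal matrix with diagonal entries in $S$ is a product of two special ones.
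\end{proof}

\subsection{Handles}
Let $W$ be a compact cobordism of dimension $n\geq6$ with $\pi_1W=\Z$. We call it \emph{admissible} if both ends are connected and their inclusions are isomorphisms on $\pi_1$. The proof of the $s$-cobordism theorem provides the following for admissible cobordisms.
\begin{itemize}
\item[(H1)] There is a handle decomposition with all indices between $2$ and $n-2$.
\item[(H2)] In this range we may add cancelling pairs, and handle slides realize every elementary change of basis in the handle complex $C_*(\wt W,\dd_-\wt W)$.
\item[(H3)] Suppose that all indices are $i$ or $i+1$, with $2\leq i\leq n-3$. By the Whitney trick, we may arrange that each term $mt^j$ of each incidence coefficient comes from exactly $|m|$ gradient trajectories, with no other trajectories between critical points.
\end{itemize}

We also use Morse's cancellation theorem in the local form given by Laudenbach \cite{Lau}. Let $H$ be a Morse function with a descending gradient-like field. Let $p,q$ be critical points such that $W^u(p)$ meets $W^s(q)$ transversely along a single trajectory. Assume that all other trajectories from $p$ cross the level $H(q)-\e$, for some $\e>0$. Then $p$ and $q$ can be removed, without creating critical points, by changing $H$ in an arbitrarily small neighborhood of the closure of $W^u(p)\cap\{H\geq H(q)-\e\}$. We only use this when that closure is compact.

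\section{Vanishing of $L^2$-homology}\label{sec:L2}

The following result replaces invertibility over the Novikov ring.

\begin{thm}\label{thm:inj}
If $A$ is an increasing operator, then $1-A$ is injective on $\ell^2(X)$.
\end{thm}

\begin{proof}
Let $k=\#(X/\pi)$. For $0<\e<1$ put $w=(1-A)^*(1-A)+\e$. If $\ker(1-A)$ has dimension $d$, then
$$\Tr\log w\leq d\log\e+k\log(\|1-A\|^2+1).$$
A non-zero invariant subspace has positive dimension, so it suffices to prove
\begin{equation}\label{eq:jensen}
\Tr\log w\geq0.
\end{equation}

Write $w=c(1-B)$ with $c=\|w\|$. Then $0\leq B\leq\rho$ for some $0<\rho<1$, and $B_{xy}=0$ unless $x,y$ are adjacent. For an operator $T$ and a set $U\sse X$, let $T_U$ be the compression of $T$ to $\ell^2(U)$. For complex $z$ with $|z|<1/\rho$, define equivariant operators on $\ell^2(X)=\bigoplus_\lambda\ell^2(X_\lambda)$ by
$$G(z)=(1-zB)^{-1},\qquad E(z)=\bigoplus_{\lambda\in\LL}\Big((1-zB_{X_\lambda^+})^{-1}\Big)_{X_\lambda}.$$
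By the spectral theorem their real parts are at least $(1-|z|\rho)/4$. This bound passes to compressions and to convex combinations. Hence all inverses and principal logarithms below exist and are holomorphic in $z$.

\medskip
\emph{Step (1) \quad The positive side of a leaf.}

Let $u$ be supported in $X_\lambda^+$. If $y\in X_\lambda$ and $A_{yx}\neq0$, then $\ell(x)\in\lambda^-$. So $Au$ vanishes on $X_\lambda$, and
$$\langle wu,u\rangle\geq\|(1-A)u\|^2\geq\|Pu\|^2,$$
where $P$ is the projection onto $\ell^2(X_\lambda)$. Thus $\|P(w_{X_\lambda^+})^{-1/2}\|\leq1$, which gives $P(w_{X_\lambda^+})^{-1}P\leq P$. This says that $E(1)\leq c$, and therefore
\begin{equation}\label{eq:side}
\Tr\log E(1)\leq k\log c.
\end{equation}

\medskip
\emph{Step (2) \quad The contribution of the junctions.}

For a junction $v$, let $U_v$ be the disjoint union of the sets $X_\lambda^-$ with $\lambda\in v$. The group $\pi$ acts freely on $Y=\{(v,x):x\in U_v\}$. On $\ell^2(Y)=\bigoplus_v\ell^2(U_v)$ define
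$$G_0=\bigoplus_v\bigoplus_{\lambda\in v}G_{X_\lambda^-},\qquad G_1=\bigoplus_vG_{U_v},\qquad K=G_1-G_0,$$
and put $G_\tau=G_0+\tau K$ for $\tau\in[0,1]$.

The set $Y$ may have infinitely many orbits, so we must check that $\|K\|_2$ is finite. Write $K=\sum_{m\geq1}z^mK_m$. In the block of $v$, the $(y,x)$ entry of $K_m$ is $(B^m)_{yx}$ if $x$ and $y$ lie in different sets $X_\lambda^-$, and is zero otherwise. If $(B^m)_{yx}\neq0$, then $x$ and $y$ lie in a connected set with at most $m+1$ elements. By Corollary \ref{cor:count} this entry occurs for at most $m$ junctions. Hence
$$\|K_m\|_2^2\leq m\sum_{x\in X/\pi}\|B^me_x\|^2\leq mk\rho^{2m}.$$
So $K(z)$ is holomorphic for the norm $\|\cdot\|_2$, and
$$I(z)=\int_0^1(1-\tau)\Tr\big[(G_\tau^{-1}K)^2\big]\,d\tau$$
is a holomorphic function on $\{|z|<1/\rho\}$. At $z=1$ the operator $G_\tau$ is positive and $K$ is self-adjoint, so the trace equals $\|G_\tau^{-1/2}KG_\tau^{-1/2}\|_2^2$. We obtain a form of Fischer's determinant inequality:
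\begin{equation}\label{eq:fischer}
I(1)\geq0.
\end{equation}

\medskip
\emph{Step (3) \quad A Mayer-Vietoris formula.}

We claim that
\begin{equation}\label{eq:MV}
\Tr\log G(z)=\Tr\log E(z)-I(z).
\end{equation}
All three terms are holomorphic and vanish at $z=0$, so it is enough to compare Taylor coefficients. We use the classical expansion of a log-determinant in closed walks, as in \cite{LeJ}.

Regard the entries $B_{xy}$, for $x,y$ adjacent, as commuting indeterminates. The \emph{support} of a monomial is the set of its indices. Consider the diagonal entry of $\log G$ or $\log E$ at $x$, or that of $\int_0^1(1-\tau)(G_\tau^{-1}K)^2d\tau$ at $(v,x)$. Its coefficient of $z^m$ is a combination of the monomials of closed walks of length $m$ based at $x$. Their supports $Z$ are connected and contain $x$, and in the third case they satisfy $n_v(Z)\geq2$. By Corollary \ref{cor:count}, a given monomial $\mu$ therefore occurs in only finitely many diagonal entries. Let $a_G(\mu)$, $a_E(\mu)$, $a_I(\mu)$ be the sums of its coefficients over all diagonal entries, in the three cases. The coefficient of $z^m$ in $\Tr\log G$ is the finite sum
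$$\sum_\mu\frac{a_G(\mu)}{\#\operatorname{Stab}(\mu)}\,\mu(B)$$
over representatives of the $\pi$-orbits of such monomials of degree $m$, and similarly in the other two cases. It remains to show that $a_G=a_E-a_I$.

Fix $\mu$ with connected support $Z$, and set to zero all indeterminates with an index outside $Z$. We may then replace $X$ by $Z$ and compute with finite matrices. Now $a_G(\mu)$ and $a_E(\mu)$ are the coefficients of $\mu$ in $\log\det G$ and $\log\det E$. In the block of a junction $v$, the function $\varphi(\tau)=\log\det G_\tau$ has $\varphi'(0)=0$, because $G_0$ is block diagonal and $K$ has zero diagonal blocks. It also has $\varphi''=-\operatorname{tr}(G_\tau^{-1}K)^2$. By Taylor's formula, $a_I(\mu)$ is the coefficient of $\mu$ in
$$\sum_v\Big(\sum_{\lambda\in v}\log\det G_{X_\lambda^-}-\log\det G_{U_v}\Big).$$

For $U\sse Z$, Jacobi's identity for complementary minors gives
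$$\log\det G_U=\log\det(1-zB)^{-1}-\log\det(1-zB_{Z\sm U})^{-1}.$$
So $\log\det G_U$ consists of the terms of $\log\det G$ whose support meets $U$. In the same way, the block of $\lambda$ in $E$ contributes the terms whose support lies in $X_\lambda^+$ and meets $X_\lambda$. Hence
$$a_E(\mu)=r(Z)\,a_G(\mu),\qquad a_I(\mu)=\sum_v\big(n_v(Z)-1\big)_+\,a_G(\mu),$$
and \eqref{eq:MV} follows from Corollary \ref{cor:count}.

Since $G(1)=cw^{-1}$, the relations \eqref{eq:side}, \eqref{eq:fischer} and \eqref{eq:MV} give
$$k\log c-\Tr\log w=\Tr\log G(1)\leq k\log c,$$
which is \eqref{eq:jensen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Analytic foliations have no null-transversal by \cite{Hae}. Passing to a double cover if necessary, we may assume that the foliation is cooriented. Let $A$ be given by Proposition \ref{prop:push}. Since $1-A$ is null-homotopic over $\Z[\pi]$, on $\ell^2$ chains it maps $\ker\dd_i$ into $\operatorname{im}\dd_{i+1}$. It is injective by Theorem \ref{thm:inj}. Hence $\dim\ker\dd_i\leq\dim\overline{\operatorname{im}\dd_{i+1}}$, and $b_i^{(2)}=0$.
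\end{proof}

Corollary \ref{cor:L2} now follows from standard facts \cite{Lu2}. A group with infinitely many ends has $b_1^{(2)}>0$, and the deficiency of a group is at most $1+b_1^{(2)}$. By Atiyah's $L^2$-index theorem, the absolute value of the signature is at most the middle $L^2$-Betti number.

\section{Existence of analytic foliations}\label{sec:Z}

In this section $\pi_1M=\Z=\langle t\rangle$. We reverse the argument of \cite{CM}: we cut $M$ into pieces on which one of the two Novikov homologies vanishes, and we assemble closed $1$-forms on these pieces into a single map $F$.

\begin{definition}
A \emph{block} is a cobordism in $M$ with a Morse function and a Morse-Smale gradient-like field, having exactly two critical points $p,q$, of indices $i+1$ and $i$, and satisfying the following condition. Label by $j$ the trajectories in $\wt M$ from a fixed lift $\wt p$ to $t^j\wt q$. Then either the largest label occurs exactly once, and the block has \emph{sign} $+1$, or the smallest label occurs exactly once, and it has sign $-1$. If both hold we choose a sign.
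\end{definition}

\begin{prop}\label{prop:blocks}
If $n\geq6$ and \eqref{eq:acyclic} holds, then $M$ is a composition of blocks.
\end{prop}

\begin{proof}
We start with an admissible cobordism whose handles have indices $i,i+1$, where $2\leq i\leq n-3$, and whose incidence matrix is a product of special matrices. We claim that it is a composition of blocks. Up to signs, permutations and elementary operations, the matrices
$$\begin{pmatrix}D_2D_1&0\\0&\mathrm{Id}\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}D_1&\mathrm{Id}\\0&D_2\end{pmatrix}$$
are equivalent. By (H2) and induction on the number of factors, we may assume that the incidence matrix is itself special. After applying (H3), we can number the critical points $p_j$ of index $i+1$ and $q_j$ of index $i$ so that no trajectory goes from $p_j$ to $q_l$ when $l>j$. Rearranging the critical values in the order $q_1,p_1,q_2,p_2,\dots$ proves the claim.

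Let $N_0,N_1\sse M$ be disjoint tubular neighborhoods of two circles representing $t$. The first is a block with indices $0,1$, and the second is a block with indices $n-1,n$. The cobordism $W$ between them is admissible. The modules $H_*(\wt N_0)$ and $H_*(\wt N_1,\dd\wt N_1)$ are killed by $t^2-1\in S$. So by \eqref{eq:acyclic} the handle complex $C_*$ of $W$ becomes acyclic over $S^{-1}\Lambda$. By (H1) we take all indices between $2$ and $n-2$.

We use the following move. Suppose that all indices are at least $i$, where $2\leq i\leq n-4$. By acyclicity there are $s\in S$ and a $\Lambda$-linear map $R:C_i\to C_{i+1}$ with $\dd R=s\cdot\mathrm{Id}$. For each $i$-handle $e$, add a cancelling pair $e',e''$ of indices $i+1,i+2$, with $\dd e''=e'$. Then slide $e'$ to $\hat e=e'+Re$. We get
$$\dd\hat e=se,\qquad \dd e''=\hat e-Re.$$
Attach the handles $e$ and $\hat e$ first. They form a cobordism with matrix $s\cdot\mathrm{Id}$. It is admissible because its indices lie between $2$ and $n-3$, so it is a composition of blocks by the claim. The rest of $W$ is admissible and has no $i$-handles. Its complex is the quotient complex, which is still acyclic over $S^{-1}\Lambda$.

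Apply the move for $i=2,\dots,n-5$. Then apply it once to the remaining cobordism turned upside down, to remove the $(n-2)$-handles. This is allowed because $S$ is preserved by $t\mapsto\pm t^{-1}$, so that the dual complex is also acyclic over $S^{-1}\Lambda$. We are left with handles of indices $n-4$ and $n-3$, and with an incidence matrix $D$ invertible over $S^{-1}\Lambda$. Apply the move a last time, with $i=n-4$ and with the matrix $R$ of Proposition \ref{prop:factor}. What remains has indices $n-3,n-2$ and incidence matrix $-R$, so the claim applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
The implication $(1)\Rightarrow(2)$ is Haefliger's theorem.

\medskip
$(2)\Rightarrow(3)$. Passing to a double cover replaces $t$ by $t^2$, and $s(t^2)\in S$ whenever $s\in S$. So we may assume that the foliation is cooriented. In each degree, the map $A$ of Proposition \ref{prop:push} is a finite matrix over $\Lambda$. Form a directed graph on its indices, with an edge of weight $j$ for each non-zero term $mt^j$ of an entry. Since $A$ is increasing, (L1) shows that no closed directed walk has total weight zero.

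All closed walks in a strongly connected component then have weights of the same sign. Otherwise, by repeating such walks many times, we would find closed walks of both signs based at one vertex, and a concatenation of suitable multiples would have weight zero. The matrix $1-A$ is block triangular with respect to these components. Expanding in cycles, each diagonal block has determinant in $1+t\Z[t]$ or in $1+t^{-1}\Z[t^{-1}]$. Thus $\det(1-A)\in S$. Over $S^{-1}\Lambda$ the chain map $1-A$ is both invertible and null-homotopic, which gives \eqref{eq:acyclic}.

\medskip
$(3)\Rightarrow(4)$. By Proposition \ref{prop:blocks} there is a Morse function $f$ on $M$, with descending gradient-like field $\xi$, such that some regular levels of $f$ cut $M$ into blocks. Let $\theta$ be a closed $1$-form which has period $1$ on $t$ and vanishes near the critical points, and let $h$ be a primitive on $\wt M$. For small $c>0$ we have
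\begin{equation}\label{eq:small}
c\,|\theta(\xi)|<|df(\xi)|
\end{equation}
away from the critical points.

Consider a block of sign $+1$, and put $H=f+ch$ on its preimage. By \eqref{eq:small}, $\xi$ is gradient-like for $H$. Choose $\wt q$ so that the largest label is $0$. One trajectory from $\wt p$ goes to $\wt q$. Each of the others either tends to some $t^j\wt q$ with $j<0$, where $H\leq H(\wt q)-c$, or reaches the lower end of the block. Trajectories in the block have bounded length, so $h$ is bounded on $W^u(\wt p)$. Hence, for $c$ small, all these other trajectories cross the level $H(\wt q)-c/2$ in the interior of the block. The closure of $W^u(\wt p)\cap\{H\geq H(\wt q)-c/2\}$ is a compact subset of $W^u(\wt p)\cup W^u(\wt q)$, so it has a neighborhood disjoint from all its translates. We cancel $\wt p$ and $\wt q$ in this neighborhood, and equivariantly in its translates. This gives a nowhere vanishing closed $1$-form on the block, equal to $df+c\theta$ near the boundary and cohomologous to $c\theta$. For a block of sign $-1$ we replace $\theta$ by $-\theta$. One value of $c$ works for all blocks.

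The forms on consecutive blocks of the same sign glue together. We obtain pieces $V_1,\dots,V_r$ with alternating signs $\e_j$, separated by levels $\{f=a_j\}$. On $V_j$ we have a nowhere vanishing form $du_j+\e_jc\theta$, with $u_j=f$ near $\dd V_j$. In thin collars of each level $\{f=a_j\}$ we replace $df$ by $g(f)\,df$. Here $g\geq1$, with $g=1$ near the outer ends of the collars and $g(f)=1/|f-a_j|$ near the level. By \eqref{eq:small} the forms still have no zero on the interiors of the pieces. Near $\{f=a_j\}$ the new functions satisfy
$$u_j=-\log|f-a_j|+\text{const},\qquad u_{j+1}=\log|f-a_j|+\text{const}.$$
Put $F=C_je^{\e_ju_j}$ on the interior of $V_j$. Since $\e_{j+1}=-\e_j$, we can choose the non-zero constants $C_j$ inductively so that $F$ is the same multiple of $(f-a_j)^{-\e_j}$ on both sides of $\{f=a_j\}$. Then $F$ extends to a smooth map $M\to\R P^1$, and $Fe^{ch}$ is a submersion along these levels. On the interior of $V_j$,
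$$d\log|Fe^{ch}|=\e_j(du_j+\e_jc\theta)\neq0.$$
So $F$ has no $\beta$-critical point for $\beta=-c\theta$.

\medskip
$(4)\Rightarrow(1)$. Fix an analytic structure on $M$. Smooth maps between closed analytic manifolds can be $C^1$-approximated by analytic ones \cite{Gra}. Applying this to a map $M\to S^1$ gives an analytic closed form $\beta+du$ cohomologous to $\beta$. The map $e^uF$ has no $(\beta+du)$-critical point. This condition is $C^1$-open, so it also holds for an analytic approximation $F'$ of $e^uF$. The level sets of the analytic submersion $F'e^{-b-u}$ descend to an analytic foliation of $M$.
\end{proof}

\begin{ex}\label{ex:knots}
Let $n\geq6$ and let $P\in\Lambda$ satisfy $P(1)=\pm1$. Attach to $S^1\times D^n$ a trivial $2$-handle, and then a $3$-handle with incidence coefficient $P$. Let $M_P$ be the boundary of the result. It has the fundamental group and the homology of $S^1\times S^{n-1}$. By Poincar\'e-Lefschetz duality, the non-zero homology modules of its universal cover are
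$$H_0=H_{n-1}=\Lambda/(t-1),\qquad H_2=\Lambda/(P(t)),\qquad H_{n-3}=\Lambda/(P(t^{-1})).$$
They are torsion modules, so the $L^2$-Betti numbers vanish. For $P=t-2$ and for $P=2t-3$, the group $H_2$ is not finitely generated, so $M_P$ does not fiber over the circle. By Theorem \ref{thm:Z}, $M_{t-2}$ has a real analytic foliation, whereas every $C^1$ foliation of $M_{2t-3}$ has a null-transversal.
\end{ex}

\end{document}
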